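\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\DD}{\mathscr D}
\newcommand{\EE}{\mathscr E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE On the condensation and thermalization\\[1mm] in finite time of a gas of massless bosons}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\medskip

\begin{abstract}
The isotropic Boltzmann equation for relativistic bosons is studied in the limit where the rest mass, or an infrared cutoff, tends to zero. The squared scattering amplitude is bounded from below, as it is for the quartic scalar interaction and for gluons. Under either of two conditions that keep the energy from escaping to infinity, a condensate is shown to form if and only if there are more particles than in the Planck distribution of the same energy. It then appears at a finite time, with all its final mass at once, and from that time on the gas is exactly at equilibrium.
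\end{abstract}

\section{Introduction}

The subject of this article is the Boltzmann equation for a homogeneous and isotropic gas of relativistic bosons with elastic collisions,
\begin{align}
&h(x_1)\frac{\partial f}{\partial t}(t,x_1)=\iint w(x_1,x_2,x_3,x_4)\,q(f)\,dx_3dx_4,\qquad x_2=x_3+x_4-x_1,\label{EQ}\\
&q(f)=f_3f_4(1+f_1)(1+f_2)-f_1f_2(1+f_3)(1+f_4),\qquad f_i=f(t,x_i),
\end{align}
when the rest mass $m$ of the particles is zero or tends to zero. The variables $x_i>0$ are kinetic energies. The momentum and the density of states are
\[
p(x)=\sqrt{x^2+2mx},\qquad h(x)=(x+m)\,p(x).
\]
The kernel $w$ is invariant under $x_1\leftrightarrow x_2$, $x_3\leftrightarrow x_4$ and $(x_1,x_2)\leftrightarrow(x_3,x_4)$. We suppose that, for some $\kappa>0$,
\begin{equation}\label{LOW}
w\ge \kappa\, w_0,\qquad\text{where}\qquad w_0=p\big(\min\{x_1,x_2,x_3,x_4\}\big).
\end{equation}

Up to the unit of time, $w_0$ is the kernel of the quartic scalar interaction (cf. \cite{ST}, \cite{EGTW}). In general $w/w_0$ is an angular average of the squared scattering amplitude, so (\ref{LOW}) holds whenever the latter is bounded from below. For two gluons it is a multiple of
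\[
3-\frac{\mathsf t\mathsf u}{\mathsf s^2}-\frac{\mathsf s\mathsf u}{\mathsf t^2}-\frac{\mathsf s\mathsf t}{\mathsf u^2},\qquad \mathsf t,\mathsf u\le 0,\quad \mathsf s+\mathsf t+\mathsf u=0,
\]
in Mandelstam variables. The last two terms are nonnegative, and remain so when a Debye mass is put in their denominators. The expression is therefore at least $11/4$, with or without screening.

We write $g=hf$ for the density of particles, and
\begin{gather*}
M_j(f)=\int x^jg\,dx,\qquad N(f)=M_0(f),\qquad E(f)=M_1(f),\\
S(f)=\int h\,\Sigma(f)\,dx,\qquad \Sigma(z)=(1+z)\log(1+z)-z\log z,
\end{gather*}
for the moments, the number of particles, the energy and the entropy. When $m=0$, the Planck distribution of energy $E$, its number of particles and its entropy are
\begin{equation}\label{PLANCK}
f_E(x)=\frac1{e^{\beta x}-1},\quad \beta=\Big(\frac{\pi^4}{15E}\Big)^{1/4},\quad N_c(E)=\frac{2\zeta(3)}{\beta^3},\quad S_E=\frac43\beta E .
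\end{equation}
If $N>N_c(E)$, the equilibrium with $N$ particles and energy $E$ contains a condensate:
\[
G_{N,E}=x^2f_E(x)\,dx+\big(N-N_c(E)\big)\delta_0 .
\]

\subsection{The condensation problem.}

Blaizot, Gelis, Liao, McLerran and Venugopalan \cite{BGLMV} observed that the gluons produced in a heavy ion collision satisfy $N>N_c(E)$. They conjectured that these gluons condense, as long as the collisions may be treated as elastic. (Processes that change the number of particles may prevent it, cf. \cite{KM}. They are absent from (\ref{EQ}).) The kinetic version of the conjecture has been explored numerically, for example in \cite{BLM}, \cite{EGTW}, \cite{XZZG}.

The massless problem has a difficulty of its own. As noticed in \cite{XZZG} and \cite{ZXZG}, the rate of exchange with the condensate is governed by the quotient of the squared amplitude by $\mathsf s$, at $\mathsf s=0$. Under (\ref{LOW}) this rate is infinite, and equation (\ref{EQ}) with $m=0$ has no meaning once a condensate is present. It must be regularized, for instance by a small mass. Two questions then arise. Does a condensate appear in a time that remains bounded when the regularization is removed? And what becomes of the gas afterwards?

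The mathematical results on condensation concern mainly the non relativistic Nordheim equation. Its isotropic measure solutions were constructed in \cite{Lu1}. Blow-up and condensation in finite time were proved in \cite{EV1}, \cite{EV2}, \cite{Lu3}, and strong convergence to equilibrium as $t\to\infty$, at an algebraic rate, in \cite{CL1}. More general interactions are treated in \cite{CL2} and \cite{LL}. The interaction between the condensate and the normal fluid was isolated and studied in \cite{CE}.

For relativistic bosons, the equilibria were described in \cite{EMV}, and solutions near equilibria without condensate were obtained for $m>0$ in \cite{BJY}. For photons scattered by electrons at equilibrium, with a regular cross section, condensation in infinite time was proved in \cite{EM}. We are not aware of any previous proof of condensation for (\ref{EQ}).

\subsection{Regularized solutions and weak solutions.}

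We use a mass and an infrared cutoff together, so that the results cover both, in any order. Given $0\le m\le1$, $0\le\eps\le 1/10$ and $2\le L\le\infty$, let
\[
I=(\eps,L),\qquad r=\max\{m,10\eps\},\qquad \Omega=\{(x_1,\dots,x_4)\in I^4:\ x_1+x_2=x_3+x_4\}.
\]
The set $\Omega$ carries the Lebesgue measure in any three of the variables. Functions on $I$ are extended by zero, and $B(I)$ is the space of bounded Borel functions.

\begin{definition}[Regularized solution]\label{D1}
Let $\eps>0$, $L<\infty$, and let $w$ be a bounded Borel kernel on $\Omega$ with the symmetries above, satisfying (\ref{LOW}). A regularized solution is a function $f\in C^1([0,\infty),B(I))$, with $\inf_If(t)>0$ for all $t$, that solves (\ref{EQ}) with the integral restricted to $\Omega$.
\end{definition}

Such solutions exist and conserve $N$ and $E$ (Lemma \ref{L21}). Their entropy production is bounded below by $\kappa\DD(f)$, where, with $u=f/(1+f)$,
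\begin{equation}\label{DEFD}
\DD(f)=\int_\Omega w_0\prod_{i=1}^4(1+f_i)\,\big(\sqrt{u_1u_2}-\sqrt{u_3u_4}\big)^2 .
\end{equation}

If $m>0$ and $w=w_0$, the cutoffs can be removed as in \cite{Lu1}. For $\varphi\in C^2_c([0,\infty))$ and $x_4=(x_1+x_2-x_3)_+$ put
\[
\Delta\varphi=\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2),\qquad
\Psi_\varphi=\frac{w_0\,\Delta\varphi}{h(x_1)h(x_2)h(x_3)} .
\]
The function $\Psi_\varphi$ extends continuously to $[0,\infty)^3$ (cf. Section \ref{SMASS}).

\begin{definition}[Weak solution for $m>0$]\label{D2}
A weak solution is a narrowly continuous family $G(t)$, $t\ge0$, of nonnegative measures on $[0,\infty)$, with constant and finite number of particles and energy, such that for all $\varphi\in C^2_c([0,\infty))$
\begin{equation}\label{WEAKM}
\frac d{dt}\int\varphi\,dG=\iiint\Psi_\varphi\,dG_1dG_2dG_3+\frac12\iint\Big(\int_0^{x_1+x_2}\Psi_\varphi\,h(x_3)\,dx_3\Big)dG_1dG_2 .
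\end{equation}
\end{definition}

\subsection{Main results.}

Our main result answers the two questions above. The time $T_*=T_*(N,E)$ in its statement is defined in Theorem \ref{T2}.

\begin{theorem}[Condensation and thermalization]\label{T1}
Let $f_k$ be regularized solutions with parameters $m_k,\eps_k,L_k,w_k$ and the same $\kappa$, such that
\begin{equation}\label{HYP}
r_k\to0,\qquad L_k\to\infty,\qquad N(f_k)\to N>0,\qquad E(f_k)\to E>0 .
\end{equation}
Suppose that one of the following conditions holds:
\begin{enumerate}[\rm(A)]
\item $L_k^2\,r_k\to0$;
\item $w_k=w_0$ and $\sup_kM_4(f_k(0))<\infty$.
\end{enumerate}
Then there are a subsequence and a time $t_c\in[0,\infty]$ with the following properties.
\begin{enumerate}[\rm(i)]
\item There is no condensate before $t_c$: for every finite $T\le t_c$ and all $\delta\in(0,1]$,
\[
\limsup_{k\to\infty}\int_0^T\!\!\int_0^\delta g_k(t,x)\,dxdt\le C(T,E,\kappa)\,\delta .
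\]
\item The gas is at equilibrium after $t_c$: for every $T>t_c$,
\[
\lim_{k\to\infty}\ \sup_{t\ge T}\int_0^\infty x\,\big|g_k(t,x)-x^2f_E(x)\big|\,dx=0 .
\]
In particular $g_k(t)\to G_{N,E}$ narrowly for every $t>t_c$.
\item If $N>N_c(E)$, then $t_c\le T_*(N,E)/\kappa$. If $N\le N_c(E)$, then $t_c=\infty$.
\end{enumerate}
\end{theorem}

In the limit, the mass of the condensate is thus a step function of time, equal to $0$ for almost every $t<t_c$ and to $N-N_c(E)$ for $t>t_c$. Condition (A) allows any kernel satisfying (\ref{LOW}), including the screened gluon kernel. It holds when the infrared regularization is removed before the ultraviolet one. Under (B) no relation between the parameters is needed.

The bound on $t_c$ comes from a property of the entropy production that does not involve the equation.

\begin{theorem}[Gap in the entropy production]\label{T2}
Let $E>0$ and $N>N_c(E)$. There exist $D_*>0$ and $r_*>0$, depending only on $N$ and $E$, such that if $r\le r_*$, $L\ge1/r_*$, and $f\ge0$ is a function on $I$ with
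\[
N(f)\ge N-r_*,\qquad E(f)\le E+r_*,\qquad \DD(f)\le D_*,
\]
then
\begin{equation}\label{CORE}
\int_0^rg\,dx\ge\frac{N-N_c(E)}2 .
\end{equation}
In particular, if $m=\eps=0$ and $L=\infty$, every $f\geq0$ with $N(f)\ge N$ and $E(f)\le E$ satisfies $\DD(f)>D_*$. We set $T_*=S_E/D_*$.
\end{theorem}

Since $0\le S(f)\le S_E$ for such functions, no solution of the massless equation that conserves $N$ and $E$ and satisfies the entropy inequality can remain a function beyond the time $T_*/\kappa$.

For the quartic interaction, the result may be stated without any cutoff.

\begin{theorem}[Small rest mass]\label{T3}
Let $G_0$ be a nonnegative measure on $[0,\infty)$ with $N>0$ particles, energy $E>0$ and a finite moment of order four. For every $m\in(0,1]$ there is a weak solution $G_m$ with $G_m(0)=G_0$, and these solutions satisfy:
\begin{enumerate}[\rm(i)]
\item If $N>N_c(E)$, then for every $T>T_*(N,E)$,
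\[
\lim_{m\to0}\ \sup_{t\ge T}\int_{[0,\infty)}x\,d\big|G_m(t)-G_{N,E}\big|=0 .
\]
\item If $N\le N_c(E)$, then for all $T>0$ and $\delta\in(0,1]$,
\[
\limsup_{m\to0}\int_0^TG_m\big(t,[0,\delta)\big)\,dt\le C(T,E,1)\,\delta .
\]
\end{enumerate}
\end{theorem}

The last result shows that the equilibrium is not reached in an initial layer. For bounded data the limit first follows the massless equation.

\begin{theorem}[Bounded data]\label{T4}
Suppose that (\ref{HYP}) and {\rm(B)} hold and that $\sup_k\|f_k(0)\|_\infty<\infty$. Then there is $t_0>0$ such that, for large $k$, the $f_k$ are uniformly bounded on $[0,t_0]$. In particular $t_c\ge t_0$. Along a subsequence, $f_k(t)$ converges weakly-$*$ for every $t\le t_0$ to a bounded weak solution of (\ref{EQ}) with $m=0$.
\end{theorem}

\begin{remark}
The non relativistic gas behaves differently. There a condensate may form for any values of $N$ and $E$ (cf. \cite{EV1}), and it then coexists with a normal fluid that is out of equilibrium. By Theorem \ref{T1}, neither of these is possible during a time interval in the massless limit.
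\end{remark}

\begin{remark}
We only treat isotropic solutions. Amplitudes that vanish at $\mathsf s=0$, as in \cite{XZZG}, and the small angle approximation of \cite{BLM} are not covered. We do not identify the limit equation between $t_0$ and $t_c$, and we do not prove that $t_c$ is independent of the subsequence. The time $T_*$ is obtained by compactness, but see Remark \ref{RBIG}.
\end{remark}

\subsection{Ideas of the proofs.}

The starting point is the method of Cort\'es and Escobedo \cite{CE}. They split a solution as $n(t)\delta_0+g(t)$. The collisions with the condensate then give $n(t)$ times a three-wave operator acting on $g$, and they remove the factor $n$ by using $\int_0^tn(s)ds$ as a new time. The same splitting in (\ref{WEAKM}) gives the factor $n(t)/m$, so the natural time of the three-wave dynamics is
\[
\frac1m\int_0^tn(s)\,ds .
\]
As $m\to0$, any positive value of $\int_0^tn\,ds$ gives that dynamics an infinite time to relax, and its only nonzero equilibria are Planck distributions. We perform the splitting on the entropy production (formula (\ref{SPLIT})), and define $t_c$ as the time at which $\int_0^tn\,ds$ starts to grow.

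It remains to show that it does start. For this we prove that a bounded entropy production leaves only $O(\delta)$ particles with energies between $r$ and $\delta$ (Lemma \ref{L31}). The particles in excess of $N_c(E)$ must then lie in $[0,r]$.

Entropy production was used to force concentration in \cite{EV1} and \cite{EV2}, and to obtain strong compactness in \cite{Lions}. The symmetrization in Lemma \ref{L22} is that of \cite{Lu3} and \cite{EV1}, and the estimate itself is of Povzner's type.

The article is organized as follows. Section \ref{SREG} deals with the regularized solutions. Section \ref{SENT} is about the functional $\DD$ and contains the proof of Theorem \ref{T2}. Theorems \ref{T1}, \ref{T3} and \ref{T4} are proved in Sections \ref{SMAIN}, \ref{SMASS} and \ref{SBDD}. Two facts about the Planck distribution are proved in the Appendix.

\section{The regularized problem.}\label{SREG}

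We often use that $p(x)\ge x$ and $h(x)\ge x^2$, and that $p(x)\le2x$ and $h(x)\le4x^2$ when $x\ge m$.

\begin{lemma}\label{L21}
Every $f_0\in B(I)$ with $\inf_I f_0>0$ is the initial value of a unique regularized solution. For all $\varphi\in B(I)$,
\begin{equation}\label{WEAK}
\frac d{dt}\int\varphi\,g\,dx=\int_\Omega w\,\Delta\varphi\,f_1f_2\Big(\frac12+f_3\Big).
\end{equation}
The quantities $N(f)$ and $E(f)$ are constant, and
\begin{equation}\label{HTH}
\frac d{dt}S(f)\ge\kappa\,\DD(f).
\end{equation}
\end{lemma}

\begin{proof}
The equation is an ordinary differential equation in $B(I)$ with a polynomial right-hand side, and
\begin{equation}\label{QQ}
q(f)=f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4).
\end{equation}
The symmetries of $w$ give (\ref{WEAK}), and the choices $\varphi=1$ and $\varphi=x$ give the conservation laws. As long as $f$ is positive, $\|f\|_{L^1}\le N(f_0)/h(\eps)$. Any two of $x_2,x_3,x_4$ may serve as variables of integration in (\ref{EQ}), so (\ref{QQ}) yields
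\[
-Cf\le\partial_tf\le C(1+\|f\|_\infty).
\]
Hence the solution is global and stays bounded away from zero on bounded time intervals.

Let $a=f_1f_2(1+f_3)(1+f_4)$ and $b=f_3f_4(1+f_1)(1+f_2)$. Since $\Sigma'(f)=-\log u$,
\[
\frac d{dt}S(f)=\frac14\int_\Omega w\,(a-b)\log\frac ab\ge\int_\Omega w\,(\sqrt a-\sqrt b)^2\ge\kappa\,\DD(f).\qedhere
\]
\end{proof}

By (\ref{HTH}) and Lemma \ref{LA2}, every sequence satisfying (\ref{HYP}) verifies
\begin{equation}\label{DINT}
\limsup_{k\to\infty}\int_0^\infty\DD(f_k(t))\,dt\le\frac{S_E}\kappa .
\end{equation}

The rate of the collisions that involve one slow particle is measured by
\[
\cN(f)=\int p\,f\,dx=\int\frac{g}{x+m}\,dx .
\]
If $m\le1$, the Cauchy--Schwarz inequality and the definition of $r$ give
\begin{equation}\label{NB}
\frac{N(f)^2}{E(f)+N(f)}\le\cN(f)\le\frac{N(f)}{m+\eps}\le\frac{10\,N(f)}r .
\end{equation}

\begin{lemma}\label{L22}
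Let $f$ be a regularized solution with $w=w_0$. There are $C,c>0$, depending only on upper bounds for $N(f)$, $1/N(f)$ and $E(f)$, such that
\begin{equation}\label{POV}
\frac d{dt}M_4(f)\le\cN(f)\,\big(C-c\,M_3(f)\big).
\end{equation}
\end{lemma}

\begin{proof}
We take $\varphi(x)=x^4$ in (\ref{WEAK}), and omit $f$ in $N$, $E$, $\cN$ and $M_j$.

(a) The cubic term. Order $x_1,x_2,x_3$ as $x<y<z$, and put $d=y-x$, $v=x+y-z$. Each of the three choices of $x_3$ occurs twice, so this term is the integral over $\{x<y<z\}$ of $2f(x)f(y)f(z)$ times
\begin{align*}
&p(x)\big[\varphi(x)+\varphi(z+d)-\varphi(y)-\varphi(z)\big]\mathbf 1_{z+d<L}\\
&\quad+p(x)\big[\varphi(y)+\varphi(z-d)-\varphi(x)-\varphi(z)\big]\\
&\quad+p(v)\big[\varphi(z)+\varphi(v)-\varphi(x)-\varphi(y)\big]\mathbf 1_{v>\eps}.
\end{align*}
The first bracket is nonnegative by convexity, so its indicator function may be dropped. The first two lines then add up to $p(x)(12z^2d^2+2d^4)\le14\,p(x)y^2z^2$. When $v>0$ we have $z-x<y$ and $z-y<y$, and the third line is at most
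\[
12\,p(x)z^2(z-x)(z-y)\le12\,p(x)y^2z^2 .
\]
Since $x^2f\le g$, the cubic term is at most $52\,\cN N^2$.

(b) The quadratic term. Order $x_1,x_2$ as $y<z$. For $x_3\in(y,z)$ we have $w_0=p(y)$, and
\[
\int_y^z\Delta\varphi\,dx_3=\frac25(z^5-y^5)-(z-y)(z^4+y^4)\le-\frac35z^5+2yz^4 .
\]
The other values of $x_3$ form a set of length at most $2y$, on which $w_0\le p(y)$ and $\Delta\varphi\le16z^4$. The quadratic term is therefore at most
\[
\iint_{y<z}p(y)\Big(34\,yz^4-\frac35z^5\Big)f(y)f(z)\,dydz\le34\,NM_2-\frac35\int z^5f(z)\int_0^zp f\,dy\,dz .
\]
We have $\int_z^\infty pf\,dy\le E/z^2$. By the lower bound in (\ref{NB}) there is then $z_0\ge1$ such that $\int_0^zpf\,dy\ge\cN/2$ for $z\ge z_0$. For these $z$ we also have $z^5f\ge z^3g/4$. The double integral is thus at least $\cN(M_3-z_0^3N)/8$. Finally $M_2\le\sqrt{EM_3}$, and Young's inequality together with the lower bound in (\ref{NB}) gives (\ref{POV}).
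\end{proof}

\section{Properties of the entropy production.}\label{SENT}

In this Section $f$ is any measurable function from $I$ to $[0,\infty)$ with finite energy, and the values $\eps=0$, $L=\infty$ are allowed. The smallest of the four energies in (\ref{DEFD}) may be any of the four variables. Calling it $y$, we obtain
\begin{equation}\label{SPLIT}
\DD(f)=4\int_Ip(y)\,\big(1+f(y)\big)\,\EE(f;y)\,dy,
\end{equation}
where, with $z=x+x'-y$,
\begin{multline}\label{DEFE}
\EE(f;y)=\iint_{x>y,\ x'>y,\ z<L}(1+f(x))(1+f(x'))(1+f(z))\\
\times\Big(\sqrt{u(y)u(z)}-\sqrt{u(x)u(x')}\Big)^2dxdx' .
\end{multline}
For $y=0$ and $u(y)=1$ this is the corresponding functional for the three-wave operator of \cite{CE}. Formula (\ref{SPLIT}) lets each particle act as a condensate for those of higher energy.

We first bound the number of slow particles outside $[0,r]$.

\begin{lemma}\label{L31}
There is an absolute constant $C$ such that, whenever $r<\delta\le1$,
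\begin{equation}\label{WIN}
\int_r^\delta g\,dx\le C\,\delta\,\Big(1+E(f)+\sqrt{\DD(f)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar f(\rho)$ be the mean value of $f$ on $J_\rho=(\rho,1.1\rho)$. We claim that, for $\rho\in(0,1]$ with $\rho\ge10\eps$,
\begin{equation}\label{STEP}
\rho^2\bar f(\rho)\le\max\Big\{(1.7\rho)^2\bar f(1.7\rho),\ 50,\ C\sqrt{\DD(f)}\Big\}.
\end{equation}
Put $F=\bar f(\rho)$. We may suppose that $F\ge50$ and $\bar f(1.7\rho)\le F/2.89$. Consider the sets
\[
X=\{x\in J_\rho:\ f(x)\ge0.9F\},\qquad Y=\{x\in J_{1.7\rho}:\ f(x)\le0.4F\}.
\]
By the definition of $F$ and by Markov's inequality,
\[
\int_Xf\,dx\ge\frac{F\rho}{100},\qquad |Y|\ge\Big(1-\frac1{1.156}\Big)\,0.17\rho\ge\frac\rho{50}.
\]
Let $x_1,x_2\in X$ and $x_3\in Y$. Then $x_4\in(0.13\rho,0.5\rho)\subset I$ and $w_0\ge0.13\rho$. Moreover
\[
\frac{f_3(1+f_1+f_2)}{f_1f_2}\le\frac89+\frac{0.4}{0.81F}\le0.9 .
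\]
With $a$ and $b$ as in the proof of Lemma \ref{L21}, formula (\ref{QQ}) gives $a-b\ge f_1f_2(1+f_3+f_4)/10$. Whatever the value of $f_4$,
\[
(\sqrt a-\sqrt b)^2\ge\frac{(a-b)^2}{4a}\ge\frac{f_1f_2}{400}\,\frac{(1+f_3+f_4)^2}{(1+f_3)(1+f_4)}\ge\frac{f_1f_2}{400}.
\]
Integration over $X\times X\times Y$ gives $\DD(f)\ge c\rho^4F^2$, which proves (\ref{STEP}).

We iterate (\ref{STEP}) until we reach $\rho'\in(1,1.7]$, where $\bar f(\rho')\le10E(f)$. It follows that $\rho^2\bar f(\rho)\le C(1+E(f)+\sqrt{\DD(f)})$. If also $\rho\ge m$, then $h\le4x^2$ on $J_\rho$ and
\[
\int_{J_\rho}g\,dx\le C\rho\,\Big(1+E(f)+\sqrt{\DD(f)}\Big).
\]
To obtain (\ref{WIN}), cover $(r,\delta)$, up to a null set, by intervals $J_\rho$ with $\rho\in[r,\delta)$ in geometric progression.
\end{proof}

The next result shows that a single value of $y$ in (\ref{SPLIT}) is enough to identify the limit of the normal fluid.

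\begin{proposition}\label{P32}
Suppose that $r_k\to0$, $L_k\to\infty$ and $\sup_kE(f_k)<\infty$. Suppose that there are points $y_k\in I_k$ such that
\[
y_k\to0,\qquad u_k(y_k)\to A\in[0,1],\qquad\EE(f_k;y_k)\to0 .
\]
Then a subsequence of $f_k$ converges in $L^1_{loc}(0,\infty)$ to a function $f_\infty$. Either $f_\infty=0$, or $A>0$ and
\begin{equation}\label{BE}
f_\infty(x)=\frac1{A^{-1}e^{\beta'x}-1}\qquad\text{for some }\beta'>0 .
\end{equation}
\end{proposition}

\begin{proof}
(a) Convergence in measure. The functions $\psi_k=\sqrt{u_k}$ take values in $[0,1]$, and by (\ref{DEFE})
\begin{equation}\label{MULT}
\psi_k(y_k)\,\psi_k(x+x'-y_k)-\psi_k(x)\psi_k(x')\to0\quad\text{in }L^2_{loc}\big((0,\infty)^2\big).
\end{equation}
If $\psi_k\to0$ in $L^1_{loc}$, we set $u=0$. Otherwise there is a compact interval $J\subset(0,\infty)$ such that, along a subsequence, $\int_J\psi_k$ has a positive limit. We integrate (\ref{MULT}) over $x'\in J$:
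\[
\psi_k(x)\int_J\psi_k-\psi_k(y_k)\int_{J+x-y_k}\psi_k\to0\quad\text{in }L^2_{loc}(0,\infty).
\]
The second term is bounded and Lipschitz in $x$, uniformly in $k$. By the Arzel\`a--Ascoli Theorem, a subsequence of $\psi_k$ converges in $L^2_{loc}$ to a continuous function $\psi\not\equiv0$, and
\[
\sqrt A\,\psi(x+x')=\psi(x)\psi(x') .
\]
Hence $A>0$ and $u:=\psi^2=Ae^{-\beta'x}$. Since $u_k\le f_k$, Fatou's Lemma gives $\int x^3u\,dx<\infty$, and so $\beta'>0$.

In both cases $u<1$ on $(0,\infty)$, and $f_k\to f_\infty=u/(1-u)$ locally in measure.

(b) Absence of concentration. Fix $0<a<b$. It is enough to find $\lambda$ such that
\[
\int_{H_k}f_k\,dx\to0,\qquad H_k=\{x\in[a,b]:\ f_k(x)>\lambda\}.
\]
If $A=0$, take $\lambda=1$. For $x,x'\in H_k$ and $k$ large, $u_k(x)u_k(x')\ge1/4$ and $u_k(y_k)\le1/16$. Therefore $\big(\int_{H_k}f_k\big)^2\le16\,\EE(f_k;y_k)$.

If $A>0$, choose $\theta\in(0,1)$ such that $u<\theta A$ on $[a/3,b]$, and $\lambda$ such that $\lambda/(1+\lambda)>\theta$. The measure of $Z_k=\{x\in[a/3,b]:u_k(x)\ge\theta A\}$ tends to zero. Let $k$ be large and $z\in H_k$. The points $x\in(z/3,z/2)$ such that neither $x$ nor $x'=z+y_k-x$ belongs to $Z_k$ form a set of measure at least $a/12$. At these points,
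\[
u_k(x)u_k(x')\le\theta^2A,\qquad u_k(y_k)u_k(z)\ge\theta A .
\]
Using $x$ and $z$ as variables in (\ref{DEFE}), we conclude that
\[
\frac a{12}\,A\,(\sqrt\theta-\theta)^2\int_{H_k}f_k\,dz\le\EE(f_k;y_k)\to0.\qedhere
\]
\end{proof}

The same functional controls the energy of the fast particles.

\begin{lemma}\label{L33}
Suppose that $L<\infty$, $E(f)\le E_1$, and that $y\in I$ satisfies $y\le1$ and $u(y)\ge1/2$. There are $R_0=R_0(E_1)$ and an absolute constant $C$ such that, for $R\ge R_0$,
\[
\int_R^\infty x\,g\,dx\le C\Big(\frac{E_1^2}{R^4}+L^2\,\EE(f;y)\Big).
\]
\end{lemma}

\begin{proof}
Take $R_0>3$. For $z\in(R,L)$ and $x\in(z/3,z/2)$, the point $x'=z+y-x$ lies in $(z/2,z)$. Let $e(x,z)$ be the integrand in (\ref{DEFE}). From
\[
\frac{u(z)}2\le u(y)u(z)\le2u(x)u(x')+2\Big(\sqrt{u(y)u(z)}-\sqrt{u(x)u(x')}\Big)^2
\]
we get $f(z)\le4(1+f(z))u(x)u(x')+4e(x,z)$. We integrate in $x$ and use that
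\[
\int_{z/3}^{z/2}u(x)u(x')\,dx\le\int_{z/3}^\infty f\,dx\le\frac{27E_1}{z^3}.
\]
If $R_0$ is large, the term that contains $f(z)$ is absorbed by the left-hand side:
\[
\frac z{12}f(z)\le4\int_{z/3}^{z/2}\big(f(x)f(x')+e(x,z)\big)\,dx .
\]
We multiply by $z^2\le\min\{6xx',L^2\}$ and integrate over $z\in(R,L)$. The Lemma follows, because $zh(z)\le4z^3$ and $\int_{R/3}^\infty xf\,dx\le9E_1/R^2$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{T2}]
If the statement is false, there are functions $f_k$, $k\geq2$, with $r_k\le1/k$, $L_k\ge k$,
\[
N(f_k)\ge N-\frac1k,\qquad E(f_k)\le E+\frac1k,\qquad\DD(f_k)\le\frac1k,
\]
for which (\ref{CORE}) fails. By (\ref{SPLIT}) and $p(y)\ge y$, there is $y_k\in(k^{-1/4},2k^{-1/4})$ such that $\EE(f_k;y_k)\le k^{-1/2}$. Along a subsequence $u_k(y_k)$ converges, and Proposition \ref{P32} applies. The limit $f_\infty$ has energy at most $E$. By Lemma \ref{LA1} it has at most $N_c(E)$ particles.

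For $0<\delta<1<R$ and $k$ large, Lemma \ref{L31} gives
\[
N-\frac1k\le\int_0^{r_k}g_k\,dx+C\delta(3+E)+\int_\delta^Rg_k\,dx+\frac{E+1}R .
\]
We let $k\to\infty$, and then $\delta\to0$, $R\to\infty$. This yields $N\le\frac12(N-N_c(E))+N_c(E)$, a contradiction. The last assertion is the case $r=0$, in which (\ref{CORE}) is impossible.
\end{proof}

\begin{remark}\label{RBIG}
Far from the threshold no compactness is needed. Let $E=1$ and let $N$ be large. If (\ref{CORE}) fails, Lemma \ref{L31} with $\delta=8/N$ gives $N^2\le C(1+\sqrt{\DD(f)})$, so we may take $D_*=cN^4$. The dilation $f(x)\mapsto f(x/\lambda)$ multiplies $N$ and $S$ by $\lambda^3$, and $E$ and $\DD$ by $\lambda^4$. Hence one may take
\[
T_*(N,E)\le C\,E^{11/4}N^{-4}\qquad\text{when }N\ge C'E^{3/4},
\]
with absolute constants $C$ and $C'$.
\end{remark}

\section{Proof of Theorem \ref{T1}.}\label{SMAIN}

The particles in $[0,r_k]$ play the role of the condensate. Following \cite{CE}, we introduce
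\[
n_k(t)=\int_0^{r_k}g_k(t,x)\,dx,\qquad\sigma_k(t)=\int_0^tn_k(s)\,ds .
\]
The functions $\sigma_k$ are nondecreasing and uniformly Lipschitz. We extract a subsequence that converges locally uniformly to a function $\sigma$, and define
\[
t_c=\sup\{t\ge0:\ \sigma(t)=0\}.
\]

\begin{proposition}\label{P41}
Suppose that $t_c<T<\infty$. Then $N>N_c(E)$, and there are times $s_k\le T$ such that
\begin{equation}\label{SMAX}
\liminf_{k\to\infty}S(f_k(s_k))\ge S_E .
\end{equation}
\end{proposition}

\begin{proof}
(a) Choice of $s_k$. Let $\nu=\sigma(T)/(2T)>0$ and $\Theta_k=\{s\in[0,T]:n_k(s)\ge\nu\}$. Since $\sigma_k(T)\le\nu T+N(f_k)|\Theta_k|$, the measure of $\Theta_k$ is bounded away from zero for large $k$. As $x+m_k\le2r_k$ on $(0,r_k)$,
\begin{equation}\label{NLOW}
\cN(f_k(s))\ge\int_0^{r_k}p\,f_k(s)\,dx\ge\frac\nu{2r_k}\qquad\forall s\in\Theta_k .
\end{equation}
Under condition (B), we integrate (\ref{POV}) in time and use (\ref{NLOW}) and the upper bound in (\ref{NB}):
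\[
\frac{c\,\nu}{2r_k}\int_{\Theta_k}M_3(f_k(s))\,ds\le M_4(f_k(0))+\frac{CT}{r_k}.
\]
This estimate and (\ref{DINT}) provide $s_k\in\Theta_k$ and a constant $C$, independent of $k$, such that $\tilde f_k=f_k(s_k)$ satisfies
\begin{equation}\label{GOOD}
\DD(\tilde f_k)\le C,\qquad\text{and, under (B),}\qquad M_3(\tilde f_k)\le C .
\end{equation}

(b) Choice of a slow particle. The points where $\tilde f_k\le1/r_k$ contribute at most $p(r_k)\le2r_k$ to the integral in (\ref{NLOW}). For large $k$ we then have
\[
\int_{\{y<r_k,\ \tilde f_k(y)>1/r_k\}}p\,\tilde f_k\,dy\ge\frac\nu{4r_k}.
\]
By (\ref{SPLIT}) and (\ref{GOOD}), there is $y_k\in(\eps_k,r_k)$ such that
\begin{equation}\label{SOFT}
\tilde f_k(y_k)>\frac1{r_k},\qquad\EE(\tilde f_k;y_k)\le C\,r_k .
\end{equation}
Proposition \ref{P32} applies with $A=1$. Every subsequence of $\tilde f_k$ has a further subsequence that converges in $L^1_{loc}(0,\infty)$, either to zero or to a Planck distribution.

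(c) Identification of the limit. The energy of $\tilde f_k$ in $(0,\delta)$ is at most $\delta N(f_k)$. Its energy in $(R,\infty)$ is at most $C/R^2$ under (B), by (\ref{GOOD}). Under (A) it is at most $C(R^{-4}+L_k^2r_k)$, by Lemma \ref{L33} and (\ref{SOFT}). In both cases every limit has energy $E$, so it is $f_E$. Therefore the whole sequence $\tilde f_k$ converges to $f_E$ in $L^1_{loc}(0,\infty)$, and (\ref{SMAX}) follows from Fatou's Lemma. Since $n_k(s_k)\ge\nu$ and $r_k\to0$, we also obtain $N\ge N_c(E)+\nu$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{T1}]
Proof of (i). By Lemma \ref{L31} and the Cauchy--Schwarz inequality,
\[
\int_0^T\!\!\int_0^\delta g_k\,dxdt\le\sigma_k(T)+C\delta\bigg(T\big(1+E(f_k)\big)+\Big(T\int_0^T\DD(f_k)\,dt\Big)^{1/2}\bigg).
\]
If $T\le t_c$, then $\sigma_k(T)\to0$, and we conclude with (\ref{DINT}).

Proof of (ii). Let $T>t_c$, and let $t_k\ge T$ be arbitrary. The entropy is nondecreasing, so Proposition \ref{P41} gives $\liminf S(f_k(t_k))\ge S_E$. By Lemma \ref{LA2},
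\[
\int_0^\infty x\,\big|g_k(t_k,x)-x^2f_E(x)\big|\,dx\to0 .
\]
This is the uniform convergence in (ii). It implies that $g_k(t)\to x^2f_E$ in $L^1(\delta,\infty)$ for all $\delta>0$ and $t>t_c$. Since $N(f_k)\to N$, the remaining $N-N_c(E)$ particles concentrate at the origin.

Proof of (iii). If $N\le N_c(E)$, then $t_c=\infty$ by Proposition \ref{P41}. Suppose that $N>N_c(E)$. By (\ref{DINT}), the set of times at which $\DD(f_k(t))>D_*$ has measure at most $T_*/\kappa+o(1)$. At all other times Theorem \ref{T2} applies if $k$ is large. Therefore
\begin{equation}\label{GROW}
\sigma(t)\ge\frac{N-N_c(E)}2\Big(t-\frac{T_*}\kappa\Big)\qquad\forall t\ge0,
\end{equation}
and $t_c\le T_*/\kappa$.
\end{proof}

\begin{remark}
Conditions (A) and (B) are not used in the proof of (\ref{GROW}). Condensation in finite time for $N>N_c(E)$ thus holds under (\ref{LOW}) and (\ref{HYP}) alone.
\end{remark}

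\section{Weak solutions for $m>0$, proof of Theorem \ref{T3}.}\label{SMASS}

We use the following result, proved in \cite[Appendix A2]{CE}. If $\varphi$ is bounded and has a bounded Lipschitz derivative, the function
\[
\Phi_\varphi=\frac{\min_i\sqrt{x_i}}{\sqrt{x_1x_2x_3}}\,\Delta\varphi,\qquad x_4=(x_1+x_2-x_3)_+,
\]
has a continuous extension to $[0,\infty)^3$ that tends to zero at infinity. For $m>0$ we have
\[
\Psi_\varphi=\Phi_\varphi\,\frac{\sqrt{\min_ix_i+2m}}{\prod_{i=1}^3(x_i+m)\sqrt{x_i+2m}},
\]
and the last factor is bounded and continuous. Hence $\Psi_\varphi$ has the same properties as $\Phi_\varphi$. It vanishes on $\{x_3\ge x_1+x_2\}$.

\begin{proposition}\label{P51}
Let $m\in(0,1]$ and let $G_0$ be as in Theorem \ref{T3}. There are regularized solutions $f^j$ with mass $m$, kernel $w_0$ and cutoffs $\eps_j\to0$, $L_j\to\infty$, such that the moments of order $0$, $1$ and $4$ of $hf^j(0)$ converge to those of $G_0$, and $hf^j(t)$ converges narrowly for every $t\ge0$ to a weak solution $G_m(t)$ with $G_m(0)=G_0$.
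\end{proposition}

\begin{proof}
We truncate $G_0$, translate it slightly to the right, mollify it and add a small constant. This gives admissible initial data that converge narrowly to $G_0$, together with the three moments. Lemma \ref{L21} provides the solutions $f^j$.

Written in terms of $hf^j$, identity (\ref{WEAK}) is (\ref{WEAKM}) with the additional restriction $x_3,x_4\in I$. In the cubic term, the restriction modifies $\Psi_\varphi$ only within a distance $\eps_j$ of $\{x_3\geq x_1+x_2\}$, or where $\max\{x_1,x_2\}\ge L_j/2$. The modification tends to zero uniformly.

The kernel of the quadratic term is continuous. With or without the restriction, it is bounded for $x_1\le x_2$ by
\[
\frac{8\|\varphi\|_\infty\,x_2}{(x_1+m)\,h(x_2)}\le\frac{8\|\varphi\|_\infty}{m^2}.
\]
When $x_1+x_2<L_j$, the restriction only removes a set of values of $x_3$ of length at most $2\eps_j$. The restricted kernels therefore converge locally uniformly.

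It follows that the functions $t\mapsto\int\varphi\,hf^j\,dx$ are uniformly Lipschitz. By (\ref{NB}) and (\ref{POV}), $M_4(f^j(t))\le C(1+t/m)$. A subsequence of $hf^j(t)$ then converges narrowly, locally uniformly in $t$, to a narrowly continuous family with $N$ particles and energy $E$. We may pass to the limit in the time integral of (\ref{WEAK}), and we obtain (\ref{WEAKM}).
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{T3}]
Let $G_m$ be given by Proposition \ref{P51}. If (i) fails, there are $T>T_*$, $\eta>0$, $m_k\to0$ and $t_k\ge T$ such that
\[
\int x\,d\big|G_{m_k}(t_k)-G_{N,E}\big|>\eta .
\]
The left-hand side is lower semicontinuous under narrow convergence. For each $k$, Proposition \ref{P51} then gives a regularized solution $f_k$ with mass $m_k$ that satisfies the same inequality at time $t_k$. We may choose it with $\eps_k\le1/k$, $L_k\ge k$, and with initial moments of order $0$, $1$ and $4$ within $1/k$ of those of $G_0$. This sequence satisfies (\ref{HYP}) and (B) with $\kappa=1$, and contradicts Theorem \ref{T1} (ii) and (iii).

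Part (ii) follows in the same way from Theorem \ref{T1} (i) and (iii). Indeed $\int_0^TG(t,[0,\delta))\,dt$ is also lower semicontinuous, by Fatou's Lemma, because $[0,\delta)$ is open in $[0,\infty)$.
\end{proof}

\section{Bounded data, proof of Theorem \ref{T4}.}\label{SBDD}

We omit the index $k$. With $W=w_0/p(x_1)\le1$, the equation reads
\begin{gather}
(x_1+m)\,\partial_tf_1=\eta-\gamma f_1,\label{GL}\\
\eta=\iint Wf_3f_4(1+f_2)\,dx_3dx_4,\qquad\gamma=\iint W\big[f_2(1+f_3+f_4)-f_3f_4\big]dx_3dx_4 .\nonumber
\end{gather}
The factor $x_1+m$ is not bounded away from zero, so we need the sign of $\gamma$.

\begin{lemma}\label{L61}
With $F=\int f\,dx$,
\[
\gamma(x_1)\ge\int(x-x_1)_+f(x)\,dx-2F\int_0^{x_1}f\,dx .
\]
\end{lemma}

\begin{proof}
In the region $x_3,x_4>x_1$, $x_2<L$, we have $W=1$ and
\[
\iint f_2(f_3+f_4)=2\iint_{x_1<x_3<x_2}f_2f_3=\Big(\int_{x_1}^Lf\,dx\Big)^2\ge\iint f_3f_4 .
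\]
In the same region $\iint f_2=\int(x-x_1)_+f\,dx$. Outside it, $x_3$ or $x_4$ is at most $x_1$, and the only negative term is bounded below by $-2F\int_0^{x_1}f\,dx$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{T4}]
Let $B\ge1$ be a bound for $\|f(0)\|_\infty$, $N(f)$, $1/N(f)$, $E(f)$, $1/E(f)$ and $M_4(f(0))$. Let $K>2B$ be a constant to be chosen, and put $\rho=K^{-2}$. Consider the largest interval $[0,t_1]\subset[0,t_0]$ on which
\begin{equation}\label{BOOT}
f\le K\quad\text{on }I,\qquad f\le2B\quad\text{on }[\rho,\infty).
\end{equation}
The constants $F_1$, $\eta_1$, $c_1$, $a$ below depend only on $B$.

On $[0,t_1]$ we have $F\le K\rho+2B+N(f)\le F_1$ and $\cN(f)\le2F_1+B$. Since $f_2\le2B+K\mathbf 1_{x_2<\rho}$,
\[
\eta\le F_1^2(1+2B)+F_1K^2\rho=:\eta_1 .
\]
By (\ref{POV}), $M_4(f)\le B+1$ if $t_0$ is small enough in terms of $B$. Half of the energy then lies in a fixed compact subset of $(0,\infty)$. Hence there are $a,c_1>0$ such that $\int(x-x_1)_+f\,dx\ge c_1$ for $x_1\le a$. We fix $K$ so large that
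\[
\rho\le a,\qquad\frac{2F_1}K\le\frac{c_1}2,\qquad K>\frac{4\eta_1}{c_1}.
\]
For $x_1<\rho$, Lemma \ref{L61} gives $\gamma\ge c_1/2$, and (\ref{GL}) gives $f\le\max\{B,2\eta_1/c_1\}<K/2$. For $x_1\ge\rho$ we have $\gamma\ge-2F_1^2$, so that $\partial_tf\le(\eta_1+4BF_1^2)/\rho$. Then $f\le3B/2$ there, if $t_0$ is small enough. Both bounds in (\ref{BOOT}) are improved, and by continuity $t_1=t_0$.

It follows that $n_k\le Kr_kh(r_k)\to0$ on $[0,t_0]$, and so $t_c\ge t_0$.

Finally let $\varphi\in C_c(0,\infty)$. The kernels in (\ref{WEAK}) converge almost everywhere to those of the massless equation, and satisfy
\[
w_0|\Delta\varphi|\le C\big(1+\min\{x_1,x_2\}\big),\qquad\int w_0|\Delta\varphi|\,dx_3\le C(1+x_1)(1+x_2).
\]
On $[0,t_0]$ the $f_k$ are uniformly bounded, and $\int_R^\infty(1+x)f_k\,dx\le2E(f_k)/R^2$ for $R\ge1$. The functions $\int\varphi\,g_k\,dx$ are therefore uniformly Lipschitz in time. Along a subsequence, $(1+x)f_k(t)$ converges weakly in $L^1$ for every $t\le t_0$, and so do its tensor products. The limit is bounded and satisfies (\ref{WEAK}), integrated in time, with $m=0$ and $I=(0,\infty)$.
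\end{proof}

\section{Appendix}

\begin{lemma}\label{LA1}
Let $m=0$ and let $f_\infty$ be given by (\ref{BE}), with $0<A\le1$. Then $N(f_\infty)\le N_c(E(f_\infty))$.
\end{lemma}

\begin{proof}
Put $Z_j=\sum_{l\ge1}A^ll^{-j}$. Then $N(f_\infty)=2Z_3\beta'^{-3}$ and $E(f_\infty)=6Z_4\beta'^{-4}$, so $N E^{-3/4}$ depends only on $A$. Since $Z_3^2\le Z_2Z_4$,
\[
A\frac d{dA}\log\big(NE^{-3/4}\big)=\frac{Z_2}{Z_3}-\frac34\frac{Z_3}{Z_4}>0 .
\]
The maximum is attained at $A=1$, where $f_\infty$ is a Planck distribution.
\end{proof}

\begin{lemma}\label{LA2}
Suppose that $r_k\to0$, $L_k\to\infty$ and $E(f_k)\to E>0$. Then $\limsup S(f_k)\le S_E$. If moreover $\liminf S(f_k)\ge S_E$, then
\[
\int_0^\infty x\,\big|g_k-x^2f_E\big|\,dx\to0 .
\]
\end{lemma}

\begin{proof}
With $\beta$ as in (\ref{PLANCK}), let $\ell(x)=-\log(1-e^{-\beta x})$ and
\[
H(x,z)=\beta xz+\ell(x)-\Sigma(z).
\]
This function is strictly convex in $z$, nonnegative, and vanishes only at $z=f_E(x)$. We have
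\[
0\le\int_{I_k}h_k\,H(x,f_k)\,dx=\beta E(f_k)+\int_{I_k}h_k\,\ell\,dx-S(f_k).
\]
By dominated convergence, the sum of the first two terms on the right tends to $\beta E+\int_0^\infty x^2\ell\,dx=S_E$. This proves the first assertion.

Under the second hypothesis the integral of $h_kH(x,f_k)$ tends to zero. Given a compact set $J\subset(0,\infty)$ and $\delta>0$, convexity gives $|z-f_E(x)|\le\delta+C(J,\delta)H(x,z)$ for $x\in J$ and $z\ge0$. Hence $xg_k\to x^3f_E$ in $L^1_{loc}(0,\infty)$. These functions are nonnegative and their integrals converge to that of the limit, so the convergence holds in $L^1(0,\infty)$.
\end{proof}

\end{document}
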